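\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\vr}{\varrho}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Pinch-off of an ideal fluid]{On the pinch-off of a two dimensional ideal fluid with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the two dimensional irrotational water wave equations with surface tension over a flat bottom, with or without gravity. We construct $C^\infty$ periodic data of positive depth whose solutions pinch off in finite time: the surface reaches the bottom at one point per period, and the fluid splits into disjoint pieces. Without gravity, this gives a free liquid sheet which breaks up into drops. The velocity and the curvature stay bounded, while the velocity gradient and the second derivative of the curvature blow up. The thickness of the neck vanishes like the $n$-th power of the remaining time, for any prescribed integer $n\ge13$. The proof adapts the front scenario used by Merle, Rapha\"el, Rodnianski and Szeftel for the implosion of a compressible fluid.
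\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}
Let $\T=\R/2\pi\mathbb Z$, identified with $[-\pi,\pi]$. An incompressible inviscid fluid fills the region $\{x\in\T,\ 0<y<h(t,x)\}$. Its velocity is $\nabla\Phi$, where $\Phi$ is harmonic and $\Phi_y=0$ on the bottom $y=0$. Let $\psi=\Phi|_{y=h}$ and $G(h)\psi=(\Phi_y-h_x\Phi_x)|_{y=h}$. The Euler equations with gravity $g\ge0$ and surface tension reduce to
\begin{equation}\label{WW}
(\text{Water waves})\qquad
\left|\begin{array}{l}
h_t=G(h)\psi\\
\psi_t+Q+gh=\kappa,
\end{array}\right.
\end{equation}
where $\kappa$ is the curvature of the surface:
\begin{equation}\label{defQ}
\kappa=\pa_x\Big(\frac{h_x}{\sqrt{1+h_x^2}}\Big),\qquad
Q=\frac{\psi_x^2}2-\frac{(h_t+h_x\psi_x)^2}{2(1+h_x^2)}.
\end{equation}
Any period and any positive coefficient of surface tension can be brought to this form by scaling.

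We address two related questions. Can a connected body of ideal fluid break into pieces in finite time? Can a smooth solution of \eqref{WW} lose its regularity?

\subsection{Breakdown of solutions for water waves}
Smooth data of positive depth generate smooth solutions for a short time \cite{Sch,ABZ,La}. Small even periodic data do so for a very long time, for almost all values of the parameters \cite{BD}.

For large data, Castro, C\'ordoba, Fefferman, Gancedo and G\'omez-Serrano discovered the splash, first without and then with surface tension \cite{CCFGG1,CCFGG2}. Coutand and Shkoller extended it to three dimensions \cite{CS1}. In a splash, the surface overturns and two parts of the fluid meet across the \emph{vacuum}. The parametrized surface and the velocity remain smooth, and the fluid remains connected.

Closing a gap filled with \emph{fluid} is harder, because the fluid has to be expelled. Fefferman, Ionescu and Lie \cite{FIL} and Coutand and Shkoller \cite{CS2} proved that an interface between two fluids cannot touch itself while the solution stays sufficiently smooth. For two fluids with surface tension, Coutand \cite{Cou} found data whose solutions must break down. For a single fluid, singularities other than the splash have been sought for a long time, see \cite{LP}.

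\subsection{Quantitative theory of pinch-off}
The available descriptions of inviscid pinch-off are formal or numerical, see \cite{EF}. In two dimensions, pinch-off was observed for vortex sheets with surface tension in \cite{HLS} and for a model of thin jets in \cite{PS}. Burton and Taborek \cite{BT} computed it for a liquid sheet in vacuum and found a self-similar regime with unbounded curvature. We know of no earlier proof that a smooth solution of \eqref{WW} pinches off, or that its surface loses regularity, in finite time.

\subsection{Statement of the result}
We place the singular time at $t=0$, and denote by $\bar u=h^{-1}\int_0^h\Phi_x\,dy$ the mean horizontal velocity.

\begin{theorem}[Finite time pinch-off]\label{main}
Let $g\ge0$, $\bar h>0$, and let $n\ge13$ be an integer. There exist $T>0$ and a solution $(h,\psi)\in C^\infty([-T,0)\times\T)$ of \eqref{WW}, even in $x$, with $h>0$ and mean depth $\bar h$, such that the following holds as $t\uparrow0$.

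\noindent{\em 1. Pinch-off.} The surface $h(t)$ converges in $C^2(\T)$ to a function $h_*$ with $h_*(0)=0$, $\kappa_*:=h_*''(0)>0$ and $h_*(x)>0$ for $x\neq0$. For some $c_*>0$,
\begin{equation}\label{rate}
\min_xh(t,x)=h(t,0)=c_*|t|^n(1+O(|t|)).
\end{equation}

\noindent{\em 2. Profile.} With $\lambda=\sqrt{h(t,0)}$, locally uniformly in $X\in\R$,
\begin{equation}\label{profile}
\frac{h(t,\lambda X)}{\lambda^2}\to1+\frac{\kappa_*}2X^2,\qquad
\frac{|t|}{\lambda}\,\bar u(t,\lambda X)\to\frac{nX}{1+\frac{\kappa_*}2X^2}.
\end{equation}

\noindent{\em 3. Blow up.} The velocity stays bounded, and for some $c>0$,
\begin{equation}\label{blow}
\|\nabla^2\Phi(t)\|_{L^\infty}\ge\frac{n-o(1)}{|t|},\qquad
\|\pa_x^2\kappa(t)\|_{L^\infty}\ge\frac{c}{t^2}.
\end{equation}

\noindent{\em 4. Finite codimensional stability.} The data at time $-T$ belong to a continuous family of smooth even data parametrized by a ball of $\R^n$. If any even perturbation, small enough in $C^\infty$, is added to this family, then some member of the new family generates a solution with properties 1--3.
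\end{theorem}

\subsection{Comments on the result}\

\noindent{\em 1. Breakup of a free sheet.} Let $g=0$ and extend $\Phi$ evenly in $y$. We obtain a solution of the free boundary Euler equations with surface tension in $\{x\in\R,\ |y|<h(t,x)\}$, with no wall and no external force. This region is connected for $t<0$. At $t=0$ it is a row of disjoint bounded drops.

\smallskip
\noindent{\em 2. Loss of regularity.} The surface remains a graph of bounded curvature, but it is unbounded in $C^4$. The singularity is thus not a splash. It agrees with the principle of \cite{FIL,CS2} that a layer of fluid cannot be squeezed out smoothly.

\smallskip
\noindent{\em 3. The mechanism.} A rigid body in an ideal fluid can reach a wall in finite time, see \cite{MR}. In our solutions, surface tension makes the surface almost rigid at the scale of the neck. The approach is so gentle that the pressure of the escaping fluid does not flatten it.

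\smallskip
\noindent{\em 4. Limitations.} Our regime differs from the one computed in \cite{BT}, and we do not claim that it is generic. The restriction $n\ge13$ comes from \eqref{numer} and is probably not optimal. Positive surface tension is essential to the proof.

\subsection{Strategy of the proof}
We follow the scheme by which Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} obtained implosion for the compressible Navier--Stokes equations.

\subsubsection{The front}
In \cite{MRRS}, renormalization puts a decaying factor in front of the viscosity. The limiting system has self-similar solutions with a free speed, and smoothness selects discrete speeds. Here the decaying factor multiplies the inertia, and the limiting profiles are \eqref{profile}. The exponent $n$ is an integer because $h(t,0)$ keeps $n+1$ bounded time derivatives up to the singular time.

\subsubsection{The red shift}
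In \cite{MRRS}, the flow is commuted with many derivatives, and the leading commutator has a good sign, interpreted as a red shift. We commute with time derivatives, as in \cite{Sch,RT}. Exactly one term of the resulting energy identity has the non-integrable size $1/|t|$. It has a good sign, because $G(h)$ decreases when the fluid becomes shallower. This gives a bound which is uniform up to the pinch-off.

\subsubsection{The unstable modes}
It remains to control the $n$ numbers $\pa_t^jh(t,0)$, $j<n$. As in \cite{MRRS}, this is done by a Brouwer argument.

\subsection{Organization}
Section \ref{sfront} describes the front and moves the equations to a fixed strip. Section \ref{slin} gives elliptic estimates which are uniform as the neck closes. Section \ref{sboot} sets up the bootstrap. Sections \ref{spoint} and \ref{senergy} contain the pointwise and energy bounds, and Section \ref{sclose} concludes. The initial data are built in Appendix \ref{app}.

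\subsection*{Constants and notations}
For $-1\le t<0$ we let
\[
k=n+1,\qquad m=\lfloor n/2\rfloor,\qquad \de=\frac2n,\qquad \vr(t,x)=(|t|^n+x^2)^{1/2}.
\]
The weight $\vr$ is $1$-Lipschitz on $\T$, with $\vr\le4$ and $|t|\le\vr^\de$. Since $n\ge13$,
\begin{equation}\label{numer}
\sup_t\int_\T\vr^{-6\de}\,dx<\infty.
\end{equation}
We write $h_j=\pa_t^jh$, and likewise $\psi_j,\phi_j,f_j,q_j,A_j,Q_j,\kappa_j$. On the strip $\Sigma=\T\times(0,1)$, with coordinates $(x,z)$, we use
\[
\nabla=(\pa_x,\pa_z),\qquad D=(\pa_x,\vr^{-2}\pa_z).
\]
For $\alpha\in\frac14+\mathbb N$, $C^\alpha$ is the H\"older space. We write $F=O_\alpha(\vr^\nu)$ if, uniformly in $t$ and $x_0\in\T$,
\[
\|F(x_0+\ell X,z)\|_{C^\alpha(|X|\le1,\ 0\le z\le1)}\lesssim\vr(x_0)^\nu,\qquad \ell=\frac{\vr(x_0)^2}{16}.
\]
Note that $\vr\sim\vr(x_0)$ for $|X|\le2$. Exponents add under products, and $\pa_x$ maps $O_{\alpha+1}(\vr^\nu)$ to $O_\alpha(\vr^{\nu-2})$.

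\section{Front renormalization}\label{sfront}

\subsection{The blow up profile}
This subsection is only motivation. For a thin layer without gravity, \eqref{WW} formally reduces to
\[
h_t+(h\bar u)_x=0,\qquad \bar u_t+\bar u\bar u_x=h_{xxx}.
\]
Let $\tau=-\log|t|$, $\lambda=|t|^{n/2}$, $X=x/\lambda$, $h=\lambda^2H$ and $\bar u=\lambda|t|^{-1}W$. Then
\[
\left|\begin{array}{l}
H_\tau-nH+\frac n2XH_X+(HW)_X=0\\[1mm]
H_{XXX}=b^2\left[W_\tau+(1-\frac n2)W+\frac n2XW_X+WW_X\right],
\end{array}\right.\qquad b=e^{-(\frac n2-1)\tau}.
\]
For $n>2$ the parameter $b$ decays. For $b=0$, the profiles \eqref{profile} are stationary solutions.

\subsection{Equivalent flow on a fixed strip}
Consider a smooth even solution of \eqref{WW} with $h>0$. Let $\phi(t,x,z)=\Phi(t,x,zh(t,x))$ and
\[
A=A(h)=\begin{pmatrix}h&-zh_x\\-zh_x&(1+z^2h_x^2)/h\end{pmatrix},\qquad\det A=1.
\]
Then
\begin{equation}\label{eqphi}
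\dv(A\nabla\phi)=0,\quad \phi|_{z=1}=\psi,\quad (A\nabla\phi)^z|_{z=0}=0,\quad (A\nabla\phi)^z|_{z=1}=h_t,
\end{equation}
where superscripts denote components. The stream function $f=\int_0^{zh}\Phi_x\,dy$ satisfies
\begin{equation}\label{eqf}
A\nabla\phi=(f_z,-f_x),\quad\dv(A\nabla f)=0,\quad f|_{z=0}=0,\quad f|_{z=1}=q.
\end{equation}
The flux $q=h\bar u$ is odd and $h_t+q_x=0$. Hence
\begin{equation}\label{flux}
q=\int_0^1(h\phi_x-zh_x\phi_z)\,dz=-\int_0^xh_t\,dx'.
\end{equation}

We regard the energy as a local functional of the pair $U=(h,\phi)$:
\[
\cH(U)=\frac12\int_\Sigma A(h)\nabla\phi\cdot\nabla\phi+\int_\T\Big(\sqrt{1+h_x^2}+\frac g2h^2\Big).
\]
For all smooth $\eta(x)$ and $\zeta(x,z)$,
\begin{equation}\label{luke}
d\cH(U)[(\eta,\zeta)]=\int_\T\big(h_t\,\zeta|_{z=1}-\psi_t\,\eta\big).
\end{equation}
This is the variational structure of Luke and Zakharov \cite{Lu,Za}. The variation in $\phi$ is given by \eqref{eqphi}. Since $\phi$ minimizes the kinetic energy among functions with trace $\psi$, the variation of this energy in $h$ is the same at fixed $\phi$ and at fixed $\psi$. It equals $\int Q\eta$ by Zakharov's formula, and \eqref{luke} follows from \eqref{WW}.

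\section{Linear theory in a degenerating strip}\label{slin}

In this section $t$ is fixed, and we assume
\begin{equation}\label{geom}
C_0^{-1}\vr^2\le h\le C_0\vr^2,\qquad|h_x|\le C_0.
\end{equation}
Constants may depend on $C_0$ but not on $t$. Inspecting the entries of $A$ gives $A\nabla\zeta\cdot\nabla\zeta\sim\vr^2|D\zeta|^2$ and, for $l\ge0$,
\begin{equation}\label{multi}
|d^lA[\eta^1,\dots,\eta^l]\nabla\zeta\cdot\nabla\zeta'|\lesssim\vr^2|D\zeta||D\zeta'|\prod_{i=1}^lw(\eta^i),\qquad w(\eta)=\frac{|\eta|}{\vr^2}+|\eta_x|.
\end{equation}

\begin{lemma}[Uniform elliptic bounds]\label{ell}
Let $v$ solve $\dv(A\nabla v-E)=0$ in $\Sigma$, with $v=v^*$ on $z=1$. On $z=0$, assume either $v=0$ or $(A\nabla v-E)^z=0$.

\noindent{\em (i)} There is $\eps_0=\eps_0(C_0)>0$ with the following property. If $v^*=0$ and $\omega(x)>0$ is Lipschitz with $\vr^2|\omega_x|\le\eps_0\omega$, then
\[
\|\omega\vr Dv\|_{L^2}\lesssim\|\omega\vr^{-1}E^x\|_{L^2}+\|\omega\vr E^z\|_{L^2}.
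\]
{\em (ii)} Let $\nu\in\R$ and $\alpha\in\frac14+\mathbb N$. If
\[
h=O_{\alpha+1}(\vr^2),\quad E^x=O_\alpha(\vr^\nu),\quad E^z=O_\alpha(\vr^{\nu-2}),\quad v^*=O_{\alpha+1}(\vr^\nu),
\]
then $v=O_{\alpha+1}(\vr^\nu)$.
\end{lemma}

\begin{proof}
{\bf step 1} Weighted bound. If $v^*=0$, then for each $x$,
\begin{equation}\label{poinc}
\|v\|_{L^2_z}\le\|v_z\|_{L^2_z}\le\vr^2\|Dv\|_{L^2_z}.
\end{equation}
Test the equation with $\omega^2v$. There is no boundary term. By \eqref{poinc}, $\|\vr\omega_xv\|_{L^2}\le\eps_0\|\omega\vr Dv\|_{L^2}$. So the term $2\int\omega vA\nabla v\cdot\nabla\omega$ is absorbed for $\eps_0$ small, and (i) follows from the Cauchy--Schwarz inequality.

\smallskip
\noindent{\bf step 2} H\"older bound. Replacing $v$ by $v-zv^*$ and $E$ by $E-A\nabla(zv^*)$, we may assume $v^*=0$. Fix $x_0$, and let $\mathsf d(x)$ be the distance from $x$ to $x_0$ for the length element $\vr^{-2}dx$. The derivative of $\log\vr$ with respect to this length is at most $\vr$ in absolute value. For each $r>0$, the set $\{\vr\ge r\}$ has length at most $2\pi r^{-2}$. Choosing $r$ with $2|\nu|r\le\eps_0$, we get
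\[
\vr(x)^{2\nu}\lesssim\vr(x_0)^{2\nu}e^{\eps_0\mathsf d(x)}.
\]
We apply (i) with $\omega=e^{-\eps_0\mathsf d}$ and use \eqref{poinc}:
\[
\int_\Sigma\omega^2v^2\,\frac{dx\,dz}{\vr^2}\lesssim\int_\T\omega^2\vr^{2\nu}\frac{dx}{\vr^2}\lesssim\vr(x_0)^{2\nu}.
\]
In the variables $(X,z)$, with $x=x_0+\ell X$, this bounds the $L^2$ norm of $v$ on $|X|\le2$ by $C\vr(x_0)^\nu$. In these variables the equation has coefficients $A^{xx}/\ell$, $A^{xz}$, $\ell A^{zz}$, which are uniformly elliptic and bounded in $C^\alpha$. Its source $(E^x,\ell E^z)$ has $C^\alpha$ norm $\lesssim\vr(x_0)^\nu$. The local Schauder estimates up to the boundary for equations in divergence form \cite{ADN} give (ii).
\end{proof}

\section{Setting up the bootstrap}\label{sboot}

\subsection{Cauchy theory}
We use the following standard result, see \cite{Sch,ABZ,La} and, for the continuation criterion, \cite{dPN}. The last three references are written on the line, and their proofs apply equally to the circle.

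\begin{theorem}[Local Cauchy theory]\label{cauchy}
Data $(h,\psi)\in C^\infty(\T)^2$ with $h>0$ generate a unique maximal smooth solution of \eqref{WW}. On compact time intervals it depends continuously on the data in $C^\infty$. It can be continued as long as $1/\min h$ and $\|(h,\psi)\|_{H^{10}}$ stay bounded.
\end{theorem}

By uniqueness, even data give even solutions.

\subsection{Norms and unstable modes}
We define the low norm and the highest energy norm by
\begin{align*}
\cN(t)&=\sum_{j\le m}\|h_j\|_{C^2}+\sum_{j\le n}\|h_j\|_{C^{5/4}}+\|h_k\|_{C^{1/4}},\\
\cE(t)&=\|\pa_xh_k\|_{L^2(\T)}+\|\vr D\phi_k\|_{L^2(\Sigma)}.
\end{align*}
The deviation of the neck from the law $|t|^n$ is measured by
\[
\xi_j(t)=\frac{h_j(t,0)-\pa_t^j|t|^n}{|t|^{n-j}}\quad(0\le j\le n),\qquad\xi=(\xi_0,\dots,\xi_{n-1})\in\R^n.
\]

\subsection{Initial data}
Let $B=\{a\in\R^n:|a|\le\frac12\}$. The next proposition is proved in Appendix \ref{app}.

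\begin{proposition}[Prepared data]\label{data}
There is $M=M(n,g,\bar h)\ge1$ such that, for all small $T>0$, there is a continuous map $B\ni a\mapsto(h^a,\psi^a)\in C^\infty(\T)^2$ with the following properties. The data are even, and $h^a$ is positive with mean $\bar h$. The solution with these data at time $-T$ satisfies
\begin{equation}\label{init}
\left|\begin{array}{l}
\cN(-T)+\cE(-T)<M\\[1mm]
\inf_{x\ne0}x^{-2}\big(h(-T,x)-h(-T,0)\big)>1/M\\[1mm]
|\xi(-T)-a|+|\xi_n(-T)|<MT.
\end{array}\right.
\end{equation}
\end{proposition}

\subsection{Bootstrap bounds}
Consider a smooth even solution which satisfies \eqref{init} for some $a\in B$. Assume that on an interval $[-T,t^*)$, with $t^*\le0$,
\begin{equation}\label{boot}
|\xi(t)|\le\frac34,\qquad\cN(t)\le2M.
\end{equation}

\begin{proposition}[Bootstrap]\label{propboot}
Let $T$ be small enough in terms of $n,g,M$. Then $\cN\le\frac32M$ on $[-T,t^*)$. If $t^*<0$, the solution extends smoothly beyond $t^*$.
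\end{proposition}

In Sections \ref{spoint}--\ref{sclose}, constants depend only on $n,g,M$ unless stated otherwise. In particular they do not depend on $T$ or $t^*$.

\section{Pointwise bounds}\label{spoint}

The next lemma says that a time derivative costs a factor $\vr^{-\de}$.

\begin{lemma}[Pointwise bounds]\label{point}
On $[-T,t^*)$, the bounds \eqref{geom} hold, and
\begin{gather}
h(t,x)-h(t,0)\ge\frac{x^2}{2M},\qquad h_1(t,0)<0,\label{sign}\\
|h_j|\lesssim\vr^{2-\de j}\quad(j\le k),\label{ph}\\
w(h_j)\lesssim\vr^{-\de j},\qquad D\phi_j=O_{1/4}(\vr^{1-\de(j+1)})\quad(j\le n).\label{pphi}
\end{gather}
\end{lemma}

\begin{proof}
{\bf step 1} The surface. Since $h_1$ is even, $|h_1(t,x)-h_1(t,0)|\le Mx^2$. Integrating in time from \eqref{init} gives the first bound of \eqref{sign} for $T$ small. From $|\xi|\le\frac34$ we get
\[
\tfrac14|t|^n\le h(t,0)\le\tfrac74|t|^n,\qquad h_1(t,0)=(\xi_1-n)|t|^{n-1}<0.
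\]
This proves \eqref{sign} and \eqref{geom}.

For $j<n$ we have $|h_j(t,0)|\lesssim|t|^{n-j}\le\vr^{2-\de j}$. The increment $h_j(t,x)-h_j(t,0)$ is $O(x^2)$ if $j\le m$. It is $O(|x|)$ if $m<j<n$, and then $2-\de j\le1$. For $j=n,k$, the function $h_j$ is bounded and $2-\de j\le0$. This proves \eqref{ph} and the bound on $w(h_j)$. Since $\ell\sim\vr^2$, the bound on $\cN$ then gives
\[
h_j=O_{5/4}(\vr^{2-\de j})\quad(j\le n),\qquad h_k=O_{1/4}(1).
\]

\noindent{\bf step 2} The velocity. Let $j\le n$. By step 1 and the second formula in \eqref{flux},
\[
q_j=O_{5/4}(\vr^{3-\de(j+1)}).
\]
By step 1 and the Leibniz rule,
\[
A_j^{xx}=O_{1/4}(\vr^{2-\de j}),\qquad A_j^{xz}=O_{1/4}(\vr^{-\de j}),\qquad A_j^{zz}=O_{1/4}(\vr^{-2-\de j}).
\]
Differentiating \eqref{eqf} in time, we see that $f_j$ solves the Dirichlet problem of Lemma \ref{ell} with $v^*=q_j$ and $E=-\sum_{i=1}^j\binom jiA_i\nabla f_{j-i}$. By induction on $j$, part (ii) gives $f_j=O_{5/4}(\vr^{3-\de(j+1)})$. Finally, \eqref{eqf} gives
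\[
\phi_x=A^{zz}f_z+A^{xz}f_x,\qquad\phi_z=-A^{xz}f_z-A^{xx}f_x.
\]
Differentiating these identities $j$ times in $t$ yields \eqref{pphi}.
\end{proof}

\section{The highest energy norm}\label{senergy}

\begin{lemma}[Uniform energy bound]\label{energy}
On $[-T,t^*)$ we have $\cE(t)\lesssim1$.
\end{lemma}

\begin{proof}
We write $U_j=(h_j,\phi_j)$. We will repeatedly use \eqref{numer}, \eqref{multi}, \eqref{pphi} and
\[
w(h_k)\lesssim\vr^{-2}+|\pa_xh_k|.
\]

\noindent{\bf step 1} Energy identity. For a fixed pair $V=(\eta,\zeta)$, the chain rule gives
\[
\pa_t^k\big(d\cH(U)[V]\big)=d^2\cH[U_k,V]+R[V].
\]
Here $R[V]$ is a linear combination of terms
\begin{equation}\label{terms}
d^{l+1}\cH[U_{j_1},\dots,U_{j_l},V],\qquad l\ge2,\quad1\le j_i\le n,\quad j_1+\dots+j_l=J,
\end{equation}
with $J=k$. The only one which contains $U_n$ is $k\,d^3\cH[U_1,U_n,V]$.

We differentiate \eqref{luke} $k$ times and then take $V=U_{k+1}$. The right hand side becomes $\int(h_{k+1}\psi_{k+1}-\psi_{k+1}h_{k+1})=0$. Therefore
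\[
\mathcal I=\tfrac12d^2\cH[U_k,U_k]+R[U_k]
\]
satisfies
\begin{equation}\label{ident}
\frac{d\mathcal I}{dt}=\Big(k+\frac12\Big)d^3\cH[U_1,U_k,U_k]+R'[U_k],
\end{equation}
where $R'$ is a linear combination of terms \eqref{terms} with $J=k+1$.

\smallskip
\noindent{\bf step 2} Lower order terms. We claim that
\begin{equation}\label{lot}
|R[U_k]|+|R'[U_k]|\lesssim1+\cE.
\end{equation}
Consider \eqref{terms} with $V=U_k$ and $J\le n+2$. The gravitational energy is quadratic and does not contribute. The length contributes $O(\cE)$, because $\pa_xh_j$ is bounded for $j\le n$.

The kinetic energy is quadratic in $\phi$. If $U_k$ enters through $\phi_k$, the integrand is bounded by
\[
\vr^2\,\vr^{1-\de(J+1)}|D\phi_k|\lesssim\vr^{-3\de}\cdot\vr|D\phi_k|.
\]
If $U_k$ enters through $h_k$, it is bounded by
\[
\vr^2\,\vr^{2-\de(J+2)}w(h_k)\lesssim\vr^{-4\de}+|\pa_xh_k|.
\]
Now \eqref{lot} follows from \eqref{numer}.

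\smallskip
\noindent{\bf step 3} Coercivity. We claim that
\begin{equation}\label{coer}
c\,\cE^2-C\le\mathcal I\le C(1+\cE^2).
\end{equation}
The kinetic energy density is $\frac12(hY^2+\phi_z^2/h)$, with $Y=\phi_x-zh_x\phi_z/h$. In $d^2\cH[U_k,U_k]$, the terms which contain an undifferentiated factor $h_k$ are bounded by
\[
\int_\Sigma\Big(1+\vr^{1-\de}|D\phi_k|+\vr^{2-2\de}w(h_k)\Big)\lesssim1+\cE.
\]
With $p=\pa_xh_k$, the remaining terms are
\begin{multline*}
\int_\Sigma\bigg[h\Big(\pa_x\phi_k-\frac{zh_x\pa_z\phi_k}h-\frac{zp\,\phi_z}h\Big)^2+\frac{(\pa_z\phi_k)^2}h+\frac{p^2}{(1+h_x^2)^{3/2}}\bigg]\\
-\int_\Sigma\beta\,p\,\pa_z\phi_k,\qquad\beta=2zY.
\end{multline*}
The first integral is comparable to $\cE^2$, since $h\sim\vr^2$ and $h_x$, $\phi_z/h$ are bounded.

We show that the second is of lower order. Let $\eps>0$. We have $\beta=O_{1/4}(\vr^{1-\de})$. By truncating and mollifying, we find $\beta_\eps$, supported in a set $\{\vr\ge r_\eps\}$ with $r_\eps>0$, such that
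\[
|\beta-\beta_\eps|\le\eps,\qquad\|\beta_\eps\|_{C^2}\le C_\eps.
\]
The contribution of $\beta-\beta_\eps$ is $O(\eps\cE^2)$. The function $\hat\phi=\phi_k-\int_0^1\phi_k\,dz$ has $H^1$ norm at most $C_\eps\cE$ on $\{\vr\ge r_\eps\}$. By the trace theorem,
\[
\Gamma(x):=\int_0^1\beta_\eps\pa_z\phi_k\,dz=\big[\beta_\eps\hat\phi\big]_{z=0}^{z=1}-\int_0^1\hat\phi\,\pa_z\beta_\eps\,dz
\]
satisfies $\|\Gamma\|_{H^{1/2}(\T)}\le C_\eps\cE$. As $h_k$ is bounded, interpolation gives
\[
\Big|\int_\T p\,\Gamma\Big|\lesssim\|h_k\|_{H^{1/2}}\|\Gamma\|_{H^{1/2}}\le C_\eps(1+\cE)^{3/2}.
\]
Fixing $\eps$ small and using \eqref{lot}, we obtain \eqref{coer}.

\smallskip
\noindent{\bf step 4} The red shift. We claim the one-sided bound
\begin{equation}\label{red}
d^3\cH[U_1,U_k,U_k]\le C(1+\cE^2).
\end{equation}
The terms in which $h_k$ occurs are bounded by
\[
\int_\Sigma\Big(\vr^{3-2\de}w(h_k)|D\phi_k|+\vr^{4-3\de}w(h_k)^2+|\pa_xh_k|^2\Big)\lesssim1+\cE^2.
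\]
There remains $\int_\Sigma dA[h_1]\nabla\phi_k\cdot\nabla\phi_k$. At the neck, $w(h_1)$ has size $1/|t|$, so this term needs a sign.

Write $\phi_k=\zeta+v$, where $\zeta$ minimizes $\int_\Sigma A\nabla\zeta\cdot\nabla\zeta$ among functions equal to $\psi_k$ on $z=1$. By \eqref{eqphi}, $v$ solves the mixed problem of Lemma \ref{ell} with $v^*=0$ and $E=-\sum_{j=1}^k\binom kjA_j\nabla\phi_{k-j}$. Since $2-\de(k+1)=-2\de$,
\[
\vr^{-1}|E^x|+\vr|E^z|\lesssim\vr^{-2\de}+\vr^{2-\de}|\pa_xh_k|.
\]
Lemma \ref{ell}(i), with $\omega=\min(\vr,\eps_0)^{-\de}$, and \eqref{numer} give
\[
\|\vr^{1-\de}Dv\|_{L^2}\lesssim1+\cE.
\]
As $w(h_1)\lesssim\vr^{-\de}$, we may replace $\phi_k$ by $\zeta$ at a cost $O(1+\cE^2)$.

Next, write $h_1=h_1(t,0)+\eta$. Then $|\eta|\lesssim x^2$ and $|\eta_x|\lesssim1$, so $w(\eta)\lesssim1$. Hence $dA[\eta]$ also contributes $O(1+\cE^2)$. We are left with
\begin{equation}\label{last}
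h_1(t,0)\int_\Sigma dA[1]\nabla\zeta\cdot\nabla\zeta.
\end{equation}
Let $\eps>0$. After a vertical translation, $\int_\Sigma A(h+\eps)\nabla\zeta\cdot\nabla\zeta$ is the Dirichlet integral over $\{-\eps<y<h\}$ of a function equal to $\psi_k$ on $y=h$. We restrict this function to $\{0<y<h\}$ and use the minimality of $\zeta$:
\[
\int_\Sigma A(h+\eps)\nabla\zeta\cdot\nabla\zeta\ge\int_\Sigma A(h)\nabla\zeta\cdot\nabla\zeta.
\]
Differentiating at $\eps=0$ shows that the integral in \eqref{last} is nonnegative. By \eqref{sign}, the term \eqref{last} is nonpositive. This proves \eqref{red}.

\smallskip
\noindent{\bf step 5} Conclusion. By \eqref{ident}--\eqref{red}, we have $d\mathcal I/dt\le C(\mathcal I+C)$. By \eqref{init} and \eqref{coer}, $\mathcal I(-T)\le C$. Gronwall's lemma and \eqref{coer} give $\cE\lesssim1$.
\end{proof}

\section{Control of low norms and proof of Theorem \ref{main}}\label{sclose}

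\subsection{Regularity from surface tension}

\begin{lemma}[Gain of regularity]\label{gain}
On $[-T,t^*)$,
\[
\sum_{j\le m+1}\|h_j\|_{C^2}+\sum_{j\le n}\|h_j\|_{H^2}+\|h_k\|_{H^1}+\|h_{k+1}\|_{H^{-1}}\lesssim1.
\]
\end{lemma}

\begin{proof}
The bound on $h_k$ follows from Lemma \ref{energy}. For $j\le n$, \eqref{WW}, \eqref{defQ} and Lemma \ref{point} give
\begin{equation}\label{bern}
\kappa_j=\psi_{j+1}+Q_j+gh_j,\qquad|Q_j|\lesssim\vr^{2-\de(j+2)}.
\end{equation}
Since $\kappa_j$ has mean zero, it is enough to estimate $\psi_{j+1}$ modulo constants.

For $i\le k$ we have $\|\vr D\phi_i\|_{L^2}\lesssim1$, by \eqref{pphi} and Lemma \ref{energy}. So the even function $\bar\phi_i=\int_0^1\phi_i\,dz$ satisfies
\[
\|\psi_i-\bar\phi_i\|_{L^2}+\|x\,\pa_x\bar\phi_i\|_{L^2}\lesssim1.
\]
Hardy's inequality $\|F-F(\pi)\|_{L^2(0,\pi)}\le2\|xF'\|_{L^2(0,\pi)}$ then bounds $\psi_i$ in $L^2$ modulo constants. Hence $\|\kappa_j\|_{L^2}\lesssim1$ for $j\le n$.

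For $j\le m+1$ we have $\de(j+2)\le\frac32$. Then $Q_j$ is bounded and $|\pa_x\psi_{j+1}|\lesssim|x|^{-1/2}$, so $\|\kappa_j\|_{L^\infty}\lesssim1$.

The odd function $\vartheta=h_x/\sqrt{1+h_x^2}$ satisfies $\vartheta_x=\kappa$ and $|\vartheta|\le1-c$. Thus $\pa_t^j\vartheta$ is bounded in $H^1$ for $j\le n$, and in $C^1$ for $j\le m+1$. Both spaces are algebras, and $h_x=\vartheta/\sqrt{1-\vartheta^2}$. This bounds the two sums.

Finally, we differentiate the first formula in \eqref{flux} $k$ times. Lemma \ref{point} gives
\[
|q_k|\lesssim1+|\pa_xh_k|+\int_0^1\vr^2|D\phi_k|\,dz.
\]
So $q_k$ is bounded in $L^2$, and $h_{k+1}=-\pa_xq_k$ is bounded in $H^{-1}$.
\end{proof}

\subsection{Closing the bootstrap}

\begin{proof}[Proof of Proposition \ref{propboot}]
Let $e_j=h_j(t)-h_j(-T)$. We integrate the bounds of Lemma \ref{gain} in time, and use interpolation and Sobolev embedding:
\begin{align*}
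\|e_j\|_{C^2}&\lesssim T&&(j\le m),\\
\|e_j\|_{C^{5/4}}&\lesssim\|e_j\|_{H^1}^{1/4}\|e_j\|_{H^2}^{3/4}\lesssim T^{1/4}&&(j\le n),\\
\|e_k\|_{C^{1/4}}&\lesssim\|e_k\|_{H^{-1}}^{1/8}\|e_k\|_{H^1}^{7/8}\lesssim T^{1/8}.
\end{align*}
Hence $\cN(t)\le M+CT^{1/8}\le\frac32M$ for $T$ small.

Suppose now that $t^*<0$, and let constants depend on $t^*$. The depth is bounded below. We claim that for $0\le i\le n$,
\[
\|h_j\|_{C^{i+5/4}}+\|\nabla\phi_j\|_{C^{i+1/4}}\lesssim1\qquad(j\le n-i).
\]
For $i=0$, this follows from \eqref{boot} and \eqref{pphi}. Assume it for some $i<n$, and let $j\le n-i-1$. By \eqref{bern}, $\kappa_j$ is bounded in $C^{i+1/4}$, so $h_j$ is bounded in $C^{i+9/4}$. So is $q_j$, by \eqref{flux}. Step 2 of the proof of Lemma \ref{point}, with $\alpha=i+\frac54$, then bounds $\nabla\phi_j$ in $C^{i+5/4}$. This proves the claim.

The mean of $\psi$ is bounded by \eqref{WW}. Therefore $(h,\psi)$ is bounded in $H^{10}$, and Theorem \ref{cauchy} extends the solution.
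\end{proof}

\subsection{Proof of Theorem \ref{main}}\

\noindent{\bf step 1} The Brouwer argument. Fix $T$ small. Consider any continuous family of smooth even data, indexed by $a\in B$, which satisfies \eqref{init}. Proposition \ref{data} provides one. The conditions \eqref{init} are open and $B$ is compact, so small even perturbations of that family also qualify. Part 4 will therefore follow together with parts 1--3.

By Proposition \ref{propboot}, each solution exists and satisfies \eqref{boot} until either $t=0$ or $|\xi|$ reaches $\frac34$. During this time $|\xi_n|\lesssim T$, because $\xi_n'=h_k(t,0)$ is bounded. By definition of $\xi_j$,
\[
|t|\,\xi_j'=(n-j)\xi_j+\xi_{j+1}\qquad(0\le j<n).
\]
Using $2|\xi_j\xi_{j+1}|\le\xi_j^2+\xi_{j+1}^2$ for $j\le n-2$, we find
\begin{equation}\label{out}
|t|\,\frac d{dt}|\xi|^2\ge|\xi|^2-CT|\xi|>0\qquad\text{when }\tfrac14\le|\xi|\le\tfrac34.
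\end{equation}

Suppose that for every $a\in B$ there is a first time $t_a<0$ at which $|\xi|=\frac34$. The crossing is transversal by \eqref{out}. So $t_a$ and $\Xi(a)=\xi(t_a)$ are continuous in $a$. If $a\in\pa B$, then $\xi(-T)=a+O(T)$, and $|\xi|$ increases on $[-T,t_a]$. Hence $\Xi|_{\pa B}$ is homotopic to the inclusion in $\R^n\setminus\{0\}$. But $\Xi$ is continuous and does not vanish on $B$, which is impossible.

Thus for some $a$ the solution exists and satisfies \eqref{boot} on all of $[-T,0)$. We fix this solution.

\smallskip
\noindent{\bf step 2} Pinch-off and profile. As $h_1$ is bounded in $C^2$, $h(t)$ converges in $C^2$ to a limit $h_*$. We have $h_*(0)=0$, and $h_*\ge x^2/(2M)$ by \eqref{sign}.

Let $\mu(t)=h(t,0)=\lambda^2$. Its derivatives of order less than $n$ tend to $0$, and its derivative of order $n+1$ is bounded. Moreover $\mu^{(n)}=(-1)^nn!+O(T)$. Taylor's formula gives \eqref{rate} with $c_*=1+O(T)$, and
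\begin{equation}\label{mu}
\frac{\mu'}\mu=-\frac{n+o(1)}{|t|},\qquad\frac{\mu''}\mu=\frac{n(n-1)+o(1)}{t^2}.
\end{equation}
Let $x=\lambda X$ with $X$ bounded, and put $H=1+\frac{\kappa_*}2X^2$. The functions $h_1,h_2$ are even and bounded in $C^2$. With \eqref{flux}, this gives
\begin{equation}\label{inner}
\begin{aligned}
h&=\mu\,(H+o(1)),&h_t&=\mu'(1+o(1)),\\
q&=-\mu'x\,(1+o(1)),\qquad&q_t&=-\mu''x\,(1+o(1)).
\end{aligned}
\end{equation}
Since $\bar u=q/h$, \eqref{profile} follows.

\smallskip
\noindent{\bf step 3} Blow up. The velocity is bounded by \eqref{pphi}. On $x=0$, $\Phi_y$ equals $0$ at the bottom and $\mu'$ at the surface. So $\|\Phi_{yy}\|_{L^\infty}\ge|\mu'|/\mu$, which is the first bound in \eqref{blow}.

For the second, let $0\le x\le\lambda$, so that $\vr\sim\lambda$ and $\vr^\de\sim|t|$. Put $e=\int_0^1z\phi_z\,dz=\psi-\int_0^1\phi\,dz$. By \eqref{flux},
\[
\pa_x(\psi-e)=\frac qh+\frac{h_xe}h.
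\]
By \eqref{pphi}, $e=O(\lambda^3/|t|)$ and $e_t=O(\lambda^3/t^2)$. Also $h_x$ and $h_{xt}$ are $O(\lambda)$. Therefore
\[
\psi_t(t,x)-\psi_t(t,0)=\int_0^x\pa_t\Big(\frac qh\Big)dx'+O\Big(\frac{\lambda^3}{t^2}\Big).
\]
By \eqref{mu} and \eqref{inner},
\[
\pa_t\Big(\frac qh\Big)=\frac x{t^2}\cdot\frac{n^2-n(n-1)H+o(1)}{H^2}.
\]
Fix $X_0\in(0,1)$ with $H(X_0)<n/(n-1)$. Then $\psi_t(t,\lambda X_0)-\psi_t(t,0)\ge c\lambda^2/t^2$ for $t$ near $0$.

In this region $Q=\frac12\psi_x^2+O(\lambda^4/t^2)$ and $gh=O(\lambda^2)$, and $\psi_x(t,0)=0$. So \eqref{WW} gives
\[
\kappa(t,\lambda X_0)-\kappa(t,0)\ge\frac{c\lambda^2}{2t^2}.
\]
As $\kappa$ is even, the left hand side is at most $\frac12\lambda^2\|\pa_x^2\kappa\|_{L^\infty}$. This proves \eqref{blow}, and Theorem \ref{main}. \qed

\appendix
\section{Construction of the initial data}\label{app}

We prove Proposition \ref{data}. For arbitrary data with a thin neck, time derivatives are large because of fast capillary waves. We remove these waves by solving the equations to high order in $\vr$, for finitely many Taylor coefficients in time.

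In this appendix $\vr=(T^n+x^2)^{1/2}$ and $s=t+T$. All bounds are uniform in small $T$ and in $a\in B$. For fixed $T$, every operation below is continuous in $a$.

\smallskip
\noindent{\bf step 1} Symbols. We use formal power series $F=\sum_jF_js^j/j!$ whose coefficients are smooth on $\{|x|\le r,\ 0\le z\le1\}$. We write $F\in\cS^\nu$ if
\[
|\pa_x^i\pa_z^lF_j|\lesssim_{i,j,l}\vr^{\nu-\de j-i}\qquad\text{for all }i,j,l.
\]
Orders add under products. The operators $\pa_x$ and $\pa_s$ lower the order by $1$ and by $\de$. Let $\Pi$ denote truncation to degree $n$ in $s$. The radius $r>0$ will be decreased finitely many times, independently of $T$ and $a$.

We start from
\[
h^{(0)}=(T-s)^n+\sum_{j<n}a_jT^{n-j}\frac{s^j}{j!}+\frac{x^2}2\in\cS^2.
\]
We call $h=h(s,x)$ \emph{admissible} if it is even in $x$ and
\[
h=\Pi h,\qquad h-h^{(0)}\in\cS^{7/2},\qquad(h-h^{(0)})|_{x=0}=0.
\]
For $r$ and $T$ small, we then have $\frac12\le\pa_x^2h_0\le2$. Hence $h_0\sim\vr^2$ and $1/h\in\cS^{-2}$.

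Fix a large integer $I$. To an admissible $h$ we associate the classical long wave expansion of the potential. Set
\begin{gather}
q=-\int_0^xh_s\,dx',\qquad\mathcal K=\sum_{i=1}^I\frac{(-1)^ih^{2i}}{(2i+1)!}\pa_x^{2i},\qquad u=\sum_{l=0}^I(-\mathcal K)^l\frac qh,\notag\\
\phi=\theta+\sum_{i=1}^I\frac{(-1)^i(zh)^{2i}}{(2i)!}\pa_x^{2i-1}u,\qquad\theta_x=u,\qquad\psi=\phi|_{z=1}.\label{series}
\end{gather}
The constant of integration in $\theta(s,x)$ will be fixed in step 3.

The nonzero coefficients of $h_s$ are bounded by nonnegative powers of $\vr$, so $q\in\cS^{3-\de}$. The operator $\mathcal K$ raises the order by $2$. Hence $u\in\cS^{1-\de}$ and $\phi-\theta\in\cS^{4-\de}$.

In the variables $(x,y)=(x,zh)$, the Laplacian of $\phi$ is $(-1)^Iy^{2I}\pa_x^{2I+1}u/(2I)!$, which lies in $\cS^{2I-\de}$. Its normal derivative vanishes at the bottom. Its horizontal flux is $h(1+\mathcal K)u$, which differs from $q$ by an element of $\cS^{2I+1}$. Integrating the Laplacian in $y$, we obtain
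\begin{equation}\label{res1}
\dv(A\nabla\phi)\in\cS^{2I},\quad(A\nabla\phi)^z|_{z=0}=0,\quad(A\nabla\phi)^z|_{z=1}-h_s\in\cS^{2I}.
\end{equation}

\smallskip
\noindent{\bf step 2} The Bernoulli equation. Define $\kappa$ and $Q$ by \eqref{defQ}, and let
\[
\cR[h]=\pa_x(\kappa-\psi_s-Q-gh).
\]
This series is odd in $x$. Each of $\pa_s\psi_x$, $Q_x$, $gh_x$ and $\pa_x(\kappa-h_{xx})$ lies in $\cS^{1-2\de}$. In particular, $\cR[h^{(0)}]\in\cS^{1-2\de}$.

Suppose that $h$ and $h+\eta$ are admissible, with $\eta\in\cS^{2+\gamma}$ and $\gamma\ge\frac32$. Replacing $h$ by $h+\eta$ changes $q$ by an element of $\cS^{3-\de+\gamma}$, and $1/h$ by an element of $\cS^{-2+\gamma}$. So it changes $u$ and $\psi_x$ by elements of $\cS^{1-\de+\gamma}$. It follows that
\begin{equation}\label{diff}
\cR[h+\eta]-\cR[h]-\eta_{xxx}\in\cS^{1-2\de+\gamma}\subset\cS^\gamma.
\end{equation}

Assume that $\Pi\cR[h]\in\cS^{\gamma-1}$ for an irrational $\gamma>\frac32$. We construct an even $\eta=\Pi\eta\in\cS^{2+\gamma}$ such that
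\[
\eta_{xxx}=-\Pi\cR[h],\qquad\eta|_{x=0}=0.
\]
For $j\le n$, the coefficient $\cR_j$ is odd and $O(\vr^\nu)$, where $\nu=\gamma-1-\de j>-\frac32$ and $\nu\ne-1$. We integrate it from $0$ if $\nu>-1$, and from $r$ if $\nu<-1$. In both cases the primitive is even and $O(\vr^{\nu+1})$. Since $\nu+1>-1$, two more integrations from $0$ give an even function which vanishes at $0$ and is $O(\vr^{\nu+3})$. Its derivatives satisfy the corresponding bounds. We take $\eta_j$ to be its negative. Then $h+\eta$ is admissible, and \eqref{diff} gives $\Pi\cR[h+\eta]\in\cS^\gamma$.

Each such step gains one order. We can start from $h^{(0)}$ with any irrational $\gamma\in(\frac32,2-2\de)$. After finitely many steps we reach an admissible $h$ with
\begin{equation}\label{res2}
\Pi\cR[h]\in\cS^{2I}.
\end{equation}

\smallskip
\noindent{\bf step 3} Extension to the circle. Let $\chi$ be an even cutoff with $0\le\chi\le1$, equal to $1$ on $|x|\le r/2$ and supported in $|x|<r$. Put
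\[
\tilde h=\chi h+(1-\chi)\bar h',\qquad\tilde u=\chi u.
\]
The constant $\bar h'$ is chosen so that $\tilde h_0$ has mean $\bar h$. For $r$ and $T$ small, $\bar h'\in[\bar h/2,2\bar h]$.

Define $\tilde\phi$ and $\tilde\psi$ by \eqref{series}, with $(\tilde h,\tilde u)$ in place of $(h,u)$. They are even and periodic, because $\tilde u$ is odd. We choose the series $\theta|_{x=0}$, with zero constant term, so that $\tilde\kappa-\tilde\psi_s-\tilde Q-g\tilde h$ vanishes at $x=0$.

Write $O_\infty$ for a bound $O_\alpha$ which holds for every $\alpha$. On $|x|\ge r/2$ we have $\vr\sim1$, so any function bounded with its derivatives is $O_\infty(\vr^{2I-3})$ there. Consequently \eqref{res1} and \eqref{res2} show that, for $j\le k$ in the first two expressions and $j\le n$ in the third,
\begin{equation}\label{res3}
\big(\dv(\tilde A\nabla\tilde\phi)\big)_j,\qquad\big((\tilde A\nabla\tilde\phi)^z|_{z=1}-\tilde h_s\big)_j,\qquad\big(\tilde\kappa-\tilde\psi_s-\tilde Q-g\tilde h\big)_j
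\end{equation}
are $O_\infty(\vr^{2I-3})$ on the whole circle.

\smallskip
\noindent{\bf step 4} The exact time derivatives. We take $(h^a,\psi^a)=(\tilde h_0,\tilde\psi_0)$. Then \eqref{geom} holds and $h^a=O_\infty(\vr^2)$. From now on $h_j,\psi_j,\phi_j$ denote the time derivatives at $t=-T$ of the exact solution with these data. We claim that for $j\le k$,
\begin{equation}\label{close}
h_j-\tilde h_j,\quad\psi_j-\tilde\psi_j,\quad\phi_j-\tilde\phi_j\ =\ O_\infty(\vr^{2I-C_j}),
\end{equation}
where the exponents $C_j$ depend only on $j$ and $n$, provided $I$ is large.

The first two differences vanish for $j=0$. Suppose that the bound holds for $h_i,\psi_i$ with $i\le j$, and for $\phi_i$ with $i<j$. By \eqref{eqphi}, the function $v=\phi_j-\tilde\phi_j$ solves the mixed problem of Lemma \ref{ell}, with $v^*=\psi_j-\tilde\psi_j$ and
\[
E=-\sum_{i=1}^j\binom ji\big(A_i\nabla\phi_{j-i}-\tilde A_i\nabla\tilde\phi_{j-i}\big)-\Big(0,\int_0^z\big(\dv(\tilde A\nabla\tilde\phi)\big)_j\,dz'\Big).
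\]
Expand the differences of products. Every resulting term contains an error \eqref{res3}, or a derivative of a difference already estimated. The other factors are $O_\infty(\vr^{-C})$, with an exponent independent of $I$. So Lemma \ref{ell}(ii) gives \eqref{close} for $\phi_j$. If $j\le n$, we then use
\[
h_{j+1}=\big((A\nabla\phi)^z|_{z=1}\big)_j,\qquad\psi_{j+1}=(\kappa-Q-gh)_j.
\]
Comparing with \eqref{res3} in the same way gives \eqref{close} for $h_{j+1}$ and $\psi_{j+1}$. This proves the claim.

We now fix $I$ so large that the differences in \eqref{close}, and their derivatives of order at most two, are $O(\vr^4)$.

\smallskip
\noindent{\bf step 5} Proof of \eqref{init}. For $j\le n$, admissibility gives $|\tilde h_j|\lesssim1$ and $|\pa_x^2\tilde h_j|\lesssim1+\vr^{3/2-\de j}$. The last bound is $O(1)$ for $j\le m$, and $O(|x|^{-1/2})$ for $j\le n$. Also $\tilde h_k=0$. With \eqref{close}, this bounds $\cN(-T)$ and $\|\pa_xh_k\|_{L^2}$. Next,
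\[
\vr|D\tilde\phi_k|\lesssim\vr^{2-\de(k+1)}=\vr^{-2\de},
\]
so $\cE(-T)$ is bounded, by \eqref{numer} and \eqref{close}.

On $|x|\le r/2$ we have $\tilde h_0(x)-\tilde h_0(0)\ge x^2/4$. Elsewhere $\tilde h_0\ge\min(r^2/16,\bar h/2)$, while $\tilde h_0(0)\le2T^n$. This gives the second line of \eqref{init}.

Finally, $\tilde h=h^{(0)}$ at $x=0$, and $h_j(0)-\tilde h_j(0)=O(T^{2n})$. Hence $\xi(-T)=a+O(T^n)$ and $\xi_n(-T)=O(T^n)$. Taking $M$ large proves Proposition \ref{data}. \qed

\begin{thebibliography}{99}
\bibitem{ADN} S. Agmon, A. Douglis, L. Nirenberg, Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions I, Comm. Pure Appl. Math. 12 (1959).
\bibitem{ABZ} T. Alazard, N. Burq, C. Zuily, On the water-wave equations with surface tension, Duke Math. J. 158 (2011).
\bibitem{BD} M. Berti, J.-M. Delort, \emph{Almost global solutions of capillary-gravity water waves equations on the circle}, Springer, 2018.
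\bibitem{BT} J. C. Burton, P. Taborek, Two-dimensional inviscid pinch-off: an example of self-similarity of the second kind, Phys. Fluids 19 (2007).
\bibitem{CCFGG1} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo, J. G\'omez-Serrano, Finite time singularities for the free boundary incompressible Euler equations, Ann. of Math. 178 (2013).
\bibitem{CCFGG2} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo, J. G\'omez-Serrano, Finite time singularities for water waves with surface tension, J. Math. Phys. 53 (2012).
\bibitem{Cou} D. Coutand, Finite-time singularity formation for incompressible Euler moving interfaces in the plane, Arch. Ration. Mech. Anal. 232 (2019).
\bibitem{CS1} D. Coutand, S. Shkoller, On the finite-time splash and splat singularities for the 3-D free-surface Euler equations, Comm. Math. Phys. 325 (2014).
\bibitem{CS2} D. Coutand, S. Shkoller, On the impossibility of finite-time splash singularities for vortex sheets, Arch. Ration. Mech. Anal. 221 (2016).
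\bibitem{EF} J. Eggers, M. A. Fontelos, \emph{Singularities: formation, structure, and propagation}, Cambridge University Press, 2015.
\bibitem{FIL} C. Fefferman, A. D. Ionescu, V. Lie, On the absence of splash singularities in the case of two-fluid interfaces, Duke Math. J. 165 (2016).
\bibitem{HLS} T. Y. Hou, J. S. Lowengrub, M. J. Shelley, The long-time motion of vortex sheets with surface tension, Phys. Fluids 9 (1997).
\bibitem{La} D. Lannes, \emph{The water waves problem}, Math. Surveys Monogr. 188, AMS, 2013.
\bibitem{LP} J.-G. Liu, R. L. Pego, In search of local singularities in ideal potential flows with free surface, preprint, 2021.
\bibitem{Lu} J. C. Luke, A variational principle for a fluid with a free surface, J. Fluid Mech. 27 (1967).
\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel, On the implosion of a three dimensional compressible fluid, arXiv:1912.11009.
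\bibitem{MR} A. Munnier, K. Ramdani, Asymptotic analysis of a Neumann problem in a domain with cusp. Application to the collision problem of rigid bodies in a perfect fluid, SIAM J. Math. Anal. 47 (2015).
\bibitem{dPN} T. de Poyferr\'e, Q.-H. Nguyen, A paradifferential reduction for the gravity-capillary waves system at low regularity and applications, Bull. Soc. Math. France 145 (2017).
\bibitem{PS} M. C. Pugh, M. J. Shelley, Singularity formation in thin jets with surface tension, Comm. Pure Appl. Math. 51 (1998).
\bibitem{RT} F. Rousset, N. Tzvetkov, Transverse instability of the line solitary water-waves, Invent. Math. 184 (2011).
\bibitem{Sch} B. Schweizer, On the three-dimensional Euler equations with a free boundary subject to surface tension, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 22 (2005).
\bibitem{Za} V. E. Zakharov, Stability of periodic waves of finite amplitude on the surface of a deep fluid, J. Appl. Mech. Tech. Phys. 9 (1968).
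\end{thebibliography}

\end{document}
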